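\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\tla}{\tilde\lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\bT}{\mathbf T}
\newcommand{\bL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\h}{\mathsf h}
\newcommand{\mE}{\mathbb E}
\allowdisplaybreaks

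\title[The ground state energy of the sine-Gordon model]{Fused L-operators over the $q$-shuffle algebra and the ground state energy of the sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ground state energy of the quantum sine-Gordon model on a circle is predicted to be given by a nonlinear integral equation (Destri and de Vega 1992), whose mass parameter is an explicit function of the coupling (Al.\ Zamolodchikov 1995). We prove both predictions for all $0<\beta^2<4\pi$, all couplings and all circumferences. We start from the description of fused K-matrices as sums over lattice paths in the $q$-shuffle algebra (Ruan 2025). Replacing words by ordered integrals of vertex operators gives bounded transfer operators that commute with the Hamiltonian. Their fusion relations and the positivity of the path weights force the Bethe equations. As a consequence we obtain the exact pressure of the two-dimensional two-component Coulomb gas on wide cylinders, throughout its range of stability.
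\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The sine-Gordon model is the two-dimensional field theory with Euclidean action
\[
\int\Big(\tfrac12|\nabla\varphi|^2-2\mu\cos\beta\varphi\Big)\,d^2x .
\]
It is a basic example in quantum integrability, where its symmetry is $U_q(\widehat{\mathfrak{sl}}_2)$. In statistical mechanics it describes the two-component Coulomb gas. The gas is stable exactly when $\beta^2<4\pi$, and in this range the theory was constructed by Fr\"ohlich \cite{Fr}.

Its ground state energy has a conjectural exact description. Destri and de Vega \cite{DdV2} obtained a nonlinear integral equation for it from a lattice regularization; see also \cite{KBP}. The equation contains a mass $M$, and the energy density should be $-\frac14M^2\tan\frac{\pi\xi}2$, where $\xi=\beta^2/(8\pi-\beta^2)$ \cite{DdV1,Za}. Al.\ Zamolodchikov \cite{Za} predicted $M$ as a function of $\mu$. These formulas underlie the thermodynamics of the Coulomb gas proposed in \cite{ST} and the massive ODE/IM correspondence of \cite{LZ}.

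The derivations assume either the factorized S-matrix or the identification of a lattice scaling limit with the field theory. To our knowledge, rigorous exact solutions of the continuum model have been confined to the free fermion point $\beta^2=4\pi$ \cite{BMW,BW}. For the massless analogue, the quantum KdV model, Conti and Masoero \cite{CM} developed the theory of the Bethe equations and their integral form, and Masoero and Ruzza \cite{MR} treated the free fermion point.

In this paper, we prove the predictions for all $0<\beta^2<4\pi$. We work with the continuum Hamiltonian and use neither an S-matrix nor a lattice Bethe ansatz.

Our tool is the $q$-shuffle algebra of Rosso \cite{Ro}. Building on the alternating words of Terwilliger \cite{Te}, Ruan \cite{Ru} wrote the fused K-matrices of every spin as sums over lattice paths of bounded height, and proved their fusion relation. We evaluate such sums on vertex operators. Their closed form serves three purposes. It gives the coefficients of Baxter's function in the massless limit. It closes the fusion hierarchy when $q$ is a root of unity. It also shows that at a root of unity two members of the hierarchy have positive weights. This yields sharp growth estimates in two opposite sectors, which together locate the Bethe roots.

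Several other ideas are taken from earlier work. The transfer operators are due to Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ1,BLZ2}, who proposed a massive version in \cite{BLZ3}. Runkel \cite{Run} studied the conservation of such operators in perturbed conformal field theory. For the relation between screening integrals and shuffle products, see \cite{SeT}. The vacuum eigenvalue in the massless limit is the result of \cite{DT,BLZ4}. Bounding vertex operators by means of a free fermion is a known device; see \cite{BMT,TL}. The interpretation of the alternating gas as an Ising chain is due to Anderson and Yuval \cite{AY}.

\section{The $q$-shuffle algebra and the sine-Gordon Hamiltonian}

We begin with notation. Let $\mathbb N=\{0,1,2,\dots\}$. Fix $0<\ka<\frac12$ and put
\[
\beta^2=8\pi\ka,\qquad \xi=\frac{\ka}{1-\ka},\qquad \rho=\frac1{2-2\ka},\qquad q=e^{i\pi\ka},\qquad [n]=\frac{q^n-q^{-n}}{q-q^{-1}} .
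\]
Note that $\frac12<\rho<1$. We also use a real twist $k$, with $p=\ka k$ and $\zeta=e^{2\pi ip}$. The letters $C,c$ denote constants that may change from line to line.

Consider words in two letters $x,y$, with charges $\ep(x)=1$ and $\ep(y)=-1$. The product $w\star w'$ is the sum of all interleavings of $w$ and $w'$, with a factor $q^{-2\ep(a)\ep(b)}$ whenever a letter $b$ of $w'$ precedes a letter $a$ of $w$. This is the shuffle product of \cite{Ro,Ru} with $q$ inverted.

Let $F$ be the Fock space of operators $b_n$ $(n\ne0)$ with $[b_m,b_n]=m\delta_{m,-n}$ and $b_n^*=b_{-n}$. Its level operator is $N=\sum_{n>0}b_{-n}b_n$. Let $\mathcal F$ be the direct sum of copies $F_{p'}$ of $F$, for $p'\in p+\ka\mathbb Z$. Let $P$ act on $F_{p'}$ by $p'$, let $\vartheta:F_{p'}\to F_{p'+\ka}$ be the identity of $F$, and put $L_0=P^2/\ka+N$. For $\ep=\pm1$ define
\[
V_\ep(u)=\vartheta^\ep e^{iu(2\ep P+\ka)}\Gamma_\ep(u),\qquad
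\Gamma_\ep(u)=\exp\Big(\ep\sqrt{2\ka}\sum_{n>0}\frac{b_{-n}e^{inu}}n\Big)\exp\Big(-\ep\sqrt{2\ka}\sum_{n>0}\frac{b_ne^{-inu}}n\Big).
\]
Then $V_\ep^*=V_{-\ep}$ and $i[L_0,V_\ep]=\partial_uV_\ep$. For distinct $u_j\in(0,2\pi)$ and $d=\sum\ep_j$, Wick's formula reads
\begin{equation}\label{wick}
V_{\ep_1}(u_1)\cdots V_{\ep_n}(u_n)=\prod_{i<j}\Big(q^{\sgn(u_i-u_j)}|e^{iu_i}-e^{iu_j}|^{2\ka}\Big)^{\ep_i\ep_j}\,
\vartheta^de^{i(2P+\ka d)\sum\ep_ju_j}\,{:}\prod_j\Gamma_{\ep_j}(u_j){:}\,.
\end{equation}
In particular,
\begin{equation}\label{exch}
V_\ep(u)V_{\ep'}(u')=q^{2\ep\ep'}V_{\ep'}(u')V_\ep(u)\qquad(0<u-u'<2\pi).
\end{equation}
Take a second copy $\tilde{\mathcal F}$ of $\mathcal F$, and let $\tilde V_\ep(u)$ be $V_\ep(-u)$ acting on it. It satisfies \eqref{exch} with $q$ inverted. On the subspace $\mathcal H\subset\mathcal F\otimes\tilde{\mathcal F}$ where $P=\tilde P$, put
\[
\Phi_\ep(u)=V_\ep(u)\tilde V_\ep(u),\qquad \Phi=\int_0^{2\pi}(\Phi_++\Phi_-)\,du,\qquad H_0=L_0+\tilde L_0-\tfrac1{12},\qquad H=H_0-\mu\Phi .
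\]
This $H$ is the sine-Gordon Hamiltonian on a circle of length $2\pi$, with $\Phi_\pm={:}e^{\pm i\beta\varphi}{:}$. We write $\one$ for the vacuum of $F_p\otimes\tilde F_p$ and $\cE_0=2\ka k^2-\frac1{12}$ for its energy. Fields are moved in Euclidean time by $e^{-t(L_0+\tilde L_0)}$.

\begin{lemma}\label{int}
Take a matrix element, between vectors of finite energy, of a time-ordered product of fields in a bounded band of the cylinder. Let each $V_\ep$ and $\tilde V_\ep$ range over a circle of fixed time. Let the $\Phi_\ep$ either range over the band or be held at distinct points. The resulting function is in $L^s$ for $1\le s<1/(2\ka)$, uniformly in the positions of the circles.
\end{lemma}

\begin{proof}
We follow \cite{Fr}. Add fixed distant charges to make each chirality neutral. Its singular factor is then $|\det(1/(w_i-w_j'))|^{2\ka}$ by Cauchy's identity. This is at most the sum over matchings of $\prod|w_i-w_j'|^{-2\ka}$. The matchings of the two chiralities form paths and cycles, and a cycle contains only fields $\Phi_\ep$. A path can be integrated one end at a time, since $2\ka s<1$. A cycle reduces to a path by the Cauchy--Schwarz inequality at one vertex, since $4\ka s<2$.
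\end{proof}

When such integrals define bounded operators, their product is given by the combined integral. Indeed, one inserts $e^{-\delta(L_0+\tilde L_0)}$ between the factors and lets $\delta\to0$, using uniform integrability.

The operator $H$ is defined through the Feynman--Kac formula for $U(t)=e^{-tH}$. The next facts are standard, and we prove them in Appendix A.

\begin{lemma}\label{ham}
The following hold.
\begin{enumerate}[(i)]
\item For $t>0$, the operator $U(t)$ is compact, entire in $\mu$, and norm continuous in $(\ka,k,\mu)$. Its Taylor series in $\mu$ is the Dyson series. For real $\mu$ it is a self-adjoint semigroup.
\item For $k=0$ and real $\mu$, the lowest eigenvalue of $H$ is simple, and its eigenvector is not orthogonal to $\one$.
\item Let $\ka<\frac14$, let $\mu$ be real and let $H\Omega=\cE\Omega$. Then $\Phi\one\in\mathcal H$, the vector $\Omega$ is in the domain of $H_0$, and $(\cE_0-\cE)\langle\Omega,\one\rangle=\mu\langle\Omega,\Phi\one\rangle$.
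\end{enumerate}
\end{lemma}

On a circle of length $R$ the Hamiltonian is $(2\pi/R)H$, with $k=0$ and with $\mu$ replaced by $\mu(R/2\pi)^{2-2\ka}$. Let $\cE_R$ be its lowest eigenvalue. This is the normalization of \cite{Za}, in which $\langle\Phi_+(w)\Phi_-(0)\rangle\sim|w|^{-4\ka}$ at short distance.

\section{The formula for the ground state energy}

To state the main result we define the Bethe equations. For $t\ge0$ put
\[
\phi(t)=2\arg\big(1-q^{-2}t^{1/\rho}\big)\in[0,2\pi(1-2\ka)).
\]
This function is strictly increasing, and $\phi(t)+\phi(1/t)=2\pi(1-2\ka)$.

\begin{definition}\label{bethe}
Let $r>0$ and $|k|<\frac12$. A \emph{Bethe sequence} with parameters $(r,k)$ is an increasing sequence $(X_j)_{j\in\mathbb Z}$ of positive numbers such that $X_j\sim2\pi j$ and $X_{-j}\sim r^2/(8\pi j)$ as $j\to\infty$, and such that
\[
Z(X_j)=2\pi(j+\tfrac12)\quad\text{for all }j,\qquad\text{where}\quad Z(X)=-4\pi p+\sum_{j\ge0}\phi(X/X_j)-\sum_{j<0}\phi(X_j/X).
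\]
For $r=0$ we make the same definition with $j\in\mathbb N$ only. We put
\[
\Sigma=\sum_{l<0\le j}\phi(X_l/X_j).
\]
\end{definition}

For $\mu>0$, define $M$ by Zamolodchikov's formula
\begin{equation}\label{mass}
M=\frac{2\,\Gamma(\xi/2)}{\sqrt\pi\,\Gamma((1+\xi)/2)}\left(\frac{\pi\mu\,\Gamma(1-\ka)}{\Gamma(\ka)}\right)^{\rho}.
\end{equation}

\begin{theorem}\label{main}
Let $0<\beta^2<4\pi$ and $\mu,R>0$. There is exactly one Bethe sequence with parameters $(MR,0)$, and
\[
\cE_R=-\frac\pi{6R}-\frac2R\,\Sigma .
\]
\end{theorem}

The equation of Destri and de Vega follows. Put
\[
G(\theta)=\int_{\mathbb R}\frac{\sinh(\pi(1-\xi)\omega/2)}{2\sinh(\pi\xi\omega/2)\cosh(\pi\omega/2)}\,e^{i\omega\theta}\frac{d\omega}{2\pi}.
\]
Let $\mathcal C$ be a contour that runs along the upper side of the real axis over a sufficiently large interval, and at a small fixed height outside it.

\begin{corollary}\label{ddv}
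The function $\mathsf Z(\theta)=Z(MRe^\theta/2)$ satisfies
\begin{align*}
\mathsf Z(\theta)&=MR\sinh\theta-2\Im\int_{\mathcal C}G(\theta-\theta')\log\big(1+e^{i\mathsf Z(\theta')}\big)\,d\theta'\qquad(\theta\in\mathbb R),\\
\cE_R&=-\frac{M^2R}4\tan\frac{\pi\xi}2-\frac M\pi\Im\int_{\mathcal C}\sinh\theta\,\log\big(1+e^{i\mathsf Z(\theta)}\big)\,d\theta .
\end{align*}
As $R\to\infty$, the last term is $O(e^{-cR})$ for some $c>0$.
\end{corollary}

\begin{remark}
Let $\Xi_{R,t}$ be the grand partition function of the neutral two-component Coulomb gas on a band of length $t$ in the cylinder of circumference $R$, with fugacity $\mu$ and inverse temperature $4\ka<2$. By the Dyson series and Lemma \ref{ham}(ii), $t^{-1}\log\Xi_{R,t}\to-\cE_R-\pi/(6R)$. Hence the pressure has the value predicted in \cite{ST}:
\[
\lim_{R\to\infty}\lim_{t\to\infty}\frac{\log\Xi_{R,t}}{Rt}=\frac{M^2}4\tan\frac{\pi\xi}2 .
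\]
\end{remark}

\begin{remark}
We do not treat $\beta^2\ge4\pi$ or the excited states. In particular, $M$ is defined by \eqref{mass}, and we make no claim about the particle spectrum.
\end{remark}

The rest of the paper proves these results. Section 4 studies Bethe sequences. Section 5 constructs the transfer operators, Section 6 computes their massless vacuum eigenvalues, and Section 7 bounds their growth. We derive the Bethe equations in Section 8 and compute the energy in Section 9.

\section{Some properties of Bethe sequences}

In this section $\theta=\log X$. Let $\{Z\}\in[-\pi,\pi)$ be the residue of $Z$ modulo $2\pi$. The next lemma is the usual passage to an integral equation; compare \cite{DdV2,CM}.

\begin{lemma}\label{nlie}
There is at most one Bethe sequence with given parameters $r\ge0$ and $k$. It satisfies
\begin{equation}\label{eqZ}
Z=X-\frac{r^2}{4X}-2\pi k-G*\{Z\},
\end{equation}
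where the convolution is in $\theta$.
\end{lemma}

\begin{proof}
Given two sequences, the numbers $\log(X_j/X_j')$ tend to zero as $|j|\to\infty$. If they are not all zero, we may assume that they attain a positive maximum at $j$. Monotonicity of $\phi$ then gives $Z(X_j)>Z'(X_j')$, where $Z'$ belongs to the second sequence. This is a contradiction.

Put $K(\theta)=\frac1{2\pi}\partial_\theta\phi(e^\theta)$. This kernel is positive, even and $O(e^{-|\theta|/\rho})$, and
\[
\hat K(s)=\int K(\theta)e^{s\theta}d\theta=\frac{\sin\pi(1-\rho)s}{\sin\pi\rho s}.
\]
Thus $\hat K(0)=1-2\ka$ and $\hat K(\pm1)=1$, and the transform of $G$ is $\hat K/(1-\hat K)$. Since $Z$ increases, $Z-\{Z\}$ is $2\pi$ times the signed counting function of the $X_j$. The definition of $Z$ therefore says
\[
Z=-4\pi p+K*(Z-\{Z\}).
\]
So the difference $f$ of the two sides of \eqref{eqZ} satisfies $f=K*f$. Also $f=o(\cosh\theta)$. If $f\neq0$, then looking at a maximum of $|f|/\cosh\theta$ shows that this ratio is constant, which is impossible.
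\end{proof}

The kernel $G$ is holomorphic near a strip $|\Im\theta|\le\eta$. The pole of its transform at $s=1$ shows that in this strip
\[
G(\theta)=ge^{-\theta}+O(e^{-2\Re\theta})\quad(\Re\theta\to\infty),\qquad g=\frac1{\hat K'(1)}=\frac1\pi\cot\frac{\pi\xi}2 .
\]
Hence $G*\{Z\}$ and its derivative are bounded in the strip, uniformly in $r$. Where $|X|+r^2/|X|$ is large, \eqref{eqZ} gives
\begin{equation}\label{imZ}
\Im Z\ge c\,(|X|+r^2/|X|)\Im\theta\qquad(0\le\Im\theta\le\eta).
\end{equation}
On the real axis, $i\{Z\}=\log(1+e^{iZ})-\log(1+e^{-iZ})$. In the region of \eqref{imZ} we move the contour of the first term up by $\eta/2$ and that of the second down by $\eta/2$. This replaces $\{Z\}d\theta$ by a measure $\nu$ that decays doubly exponentially in that region. Put
\[
J=\int X\,d\nu,\qquad D=\frac{r^2}4+gJ .
\]
Dominated convergence gives $Z=X-2\pi k-D/X+o(1/X)$ as $X\to\infty$. Therefore
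\begin{equation}\label{roots}
X_j=2\pi(j+\tfrac12+k)+\frac{D+o(1)}{2\pi j}\qquad(j\to\infty).
\end{equation}

\begin{lemma}\label{sum}
Let $(X_j)$ and $(X^0_j)$ be Bethe sequences with parameters $(r,k)$ and $(0,k)$, and let $J_0,D_0$ belong to the latter. Then $\Sigma=(D-D_0)/(2\pi g)$. If $k=0$, then $J_0=\pi^2/6$.
\end{lemma}

\begin{proof}
Add the Bethe equations for $0\le j<n$. The terms $\phi(X_j/X_i)$ with $0\le i,j<n$ sum to $\pi(1-2\ka)n^2$. Subtracting the same identity for $(X_j^0)$ gives
\[
\Sigma=\lim_{n\to\infty}\sum_{0\le j<n\le i}\big(\phi(X_j/X_i)-\phi(X^0_j/X^0_i)\big).
\]
By \eqref{roots}, $\log(X_j/X_j^0)=(D-D_0+o(1))/(2\pi j)^2$. The right side is thus a limit of Riemann sums in $a=j/n$ and $b=i/n$. They are dominated by the integrable function $Ca^{-2}(a/b)^{1/\rho}$. Hence
\[
\Sigma=\frac{D-D_0}{2\pi}\iint_{0<a<1<b}K\Big(\log\frac ba\Big)\big(a^{-2}-b^{-2}\big)\,da\,db=\frac{D-D_0}{2\pi}\hat K'(1).
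\]
For $r=k=0$ the measure $\nu$ is finite, and $X=\partial_\theta Z+G'*\nu$. Since $G'$ is odd,
\[
J_0=\int\partial_\theta Z\,d\nu=2\Im\int_0^{i\infty}\log(1+e^{iZ})\,dZ=\frac{\pi^2}6.\qedhere
\]
\end{proof}

\section{Some properties of the L-operators}

We first show that words act by bounded operators.

\begin{lemma}\label{holder}
For an interval $Y\subset[0,2\pi]$ we have $\|\int_YV_\ep(u)\,du\|\le C|Y|^{1-\ka}$.
\end{lemma}

\begin{proof}
Let $\Gamma'_\ep$ be defined like $\Gamma_\ep$, on another Fock space and with parameter $\ka'=\frac12-\ka$. By the boson-fermion correspondence, $\Gamma_\ep\otimes\Gamma_\ep'$ is a free fermion field between two adjacent charge sectors, tensored with an identity operator. Hence
\[
\Big\|\int f\,\Gamma_\ep\otimes\Gamma'_\ep\,du\Big\|\le\sqrt{2\pi}\,\|f\|_{L^2}.
\]
Choose $u_0\in Y$ and put $w=e^{iu_0-|Y|}$. The vector $v=\exp(\ep\sqrt{2\ka'}\sum w^nb_{-n}/n)1$ has norm $(1-|w|^2)^{-\ka'}$, and $\langle v,\Gamma'_\ep(u)1\rangle=(1-\bar we^{iu})^{-2\ka'}$. Take this matrix element in the second factor, with
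\[
f(u)=1_Y(u)\,e^{iu(2\ep p'+\ka)}(1-\bar we^{iu})^{2\ka'}.
\]
On each $F_{p'}$ we obtain the bound $C|Y|^{1/2+2\ka'-\ka'}=C|Y|^{1-\ka}$.
\end{proof}

Since $1-\ka>\frac12$, the iterated integrals of the $V_\ep$ and $\tilde V_\ep$ exist as Young integrals in operator norm. By \cite[Chapters 1 and 3]{LCL}, an $n$-fold iterated integral has norm at most
\begin{equation}\label{young}
C^n/\Gamma(1+n(1-\ka)).
\end{equation}
It is the norm limit of the sums over ordered products of distinct intervals of a partition. By Lemma \ref{int}, its matrix elements are the ordinary integrals of \eqref{wick}. For a word $w=a_1\cdots a_n$ put
\[
I(w)=\int_{2\pi>u_1>\dots>u_n>0}V_{\ep(a_1)}(u_1)\cdots V_{\ep(a_n)}(u_n)\,du .
\]
Then \eqref{exch} gives $I(w)I(w')=I(w\star w')$.

For $m\in\mathbb N$ let $W_m$ have a basis $v_0,\dots,v_m$, and put
\[
\h v_i=(2i-m)v_i,\qquad \mathsf ev_{i-1}=\gamma_iv_i,\qquad \mathsf fv_i=\gamma_iv_{i-1},\qquad \gamma_i^2=[i][m+1-i].
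\]
The evaluation module $W_m(a)$ of $U_q(\widehat{\mathfrak{sl}}_2)$ is given by $e_+=a\mathsf e$, $e_-=a\mathsf f$, $f_+=a^{-1}\mathsf f$, $f_-=a^{-1}\mathsf e$. We have $[e_\ep,f_{\ep'}]=\delta_{\ep\ep'}[\ep\h]$. The coproduct sends $e_\ep$ to $e_\ep\otimes q^{\ep\h/2}+q^{-\ep\h/2}\otimes e_\ep$, and likewise for $f_\ep$.

\begin{definition}
For a finite-dimensional module $W$ and $\la,\tla\in\mathbb C$, put
\[
\cA(u)=\sum_\ep\big(q^{1/2}\la V_\ep(u)e_\ep+q^{-1/2}\tla\tilde V_\ep(u)f_\ep\big),\qquad
\bL_Y=\sum_{n\in\mathbb N}\int_{u_1>\dots>u_n,\ u_j\in Y}\cA(u_1)\cdots\cA(u_n)\,du .
\]
With $\Theta=e^{-i\pi(P+\tilde P)\h/2}$, define $\bT_W=\tr_W(\Theta\bL_{[0,2\pi]}\Theta)$. This operator preserves $\mathcal H$, and we restrict it there. We always impose
\begin{equation}\label{link}
\la\tla=\mu\sin\pi\ka,\qquad z=\la^2,\qquad\tilde z=\tla^2 .
\end{equation}
For fixed $\mu$, we write $\bT^{(m)}(z)$ when $W=W_m(1)$, and $\bT=\bT^{(1)}$.
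\end{definition}

By \eqref{young}, $\bT^{(m)}$ is entire in $(\la,\tla)$, with norm at most $Ce^{C(|z|^\rho+|\tilde z|^\rho)}$. We write $\bT^{(m)}_0$ for its value at $\tla=0$, and $\bT=\bT_0+\tla\bT_1+\cdots$.

Let $w$ be a word with $n$ letters of each kind. Read it from the right, and let $h_1,\dots,h_n$ be the accumulated charges just after the letters $x$. On $F_p$ we have
\begin{equation}\label{paths}
\bT_0^{(m)}(z)=\sum_{n,w}(qz)^n\sum_{i=0}^m\zeta^{m-2i}\prod_{a=1}^n[i+h_a][m+1-i-h_a]\;I(w).
\end{equation}
The term $i=m$ is $\zeta^{-m}I(\Delta^{(-m)}(-qz))$, where $\Delta^{(-m)}$ is the generating function of Catalan words in \cite{Ru}. The other terms correspond to the remaining diagonal entries of the fused K-matrix.

Next we record a symmetry. Suppose that the $\gamma_i$ are real and $\gamma_i=\gamma_{m+1-i}$. Consider a term of the $(i,j)$-entry of $\bL_Y$ whose two chiralities have total charges $d,\tilde d$. By \eqref{exch}, its adjoint is $q^{\tilde d^2-d^2}$ times the reflected term of the $(m-i,m-j)$-entry, with $\la,\tla$ conjugated. On the diagonal $d=\tilde d$, so for real $\mu$,
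\begin{equation}\label{real}
\bT(z)^*=\bT(\bar z).
\end{equation}

\begin{proposition}\label{fusion}
For $m\ge1$,
\[
\bT(q^mz)\bT^{(m)}(q^{-1}z)=\bT^{(m+1)}(z)+\bT^{(m-1)}(q^{-2}z).
\]
If $\ka$ is rational with denominator $\ell$, then $\bT^{(\ell)}(z)-\bT^{(\ell-2)}(z)=\zeta^\ell+\zeta^{-\ell}$.
\end{proposition}

\begin{proof}
On a tensor product, $\cA=\cA'+\cA''$ with $\cA'=\Theta_2^{-1}\cA_1\Theta_2$ and $\cA''=\Theta_1\cA_2\Theta_1^{-1}$. For $u>u'$, the operators $\cA''(u)$ and $\cA'(u')$ commute. Indeed, for terms of equal chirality the exchange factor of the matrices cancels that of \eqref{exch}, and for terms of opposite chirality both factors are $1$. The ordered exponential therefore factors, and
\[
(\Theta\bL\Theta)_{12}=(\Theta\bL\Theta)_1(\Theta\bL\Theta)_2 .
\]
So $\bT_W$ is multiplicative in $W$. It depends on $W$ only through the traces of words in $e_\ep,f_\ep$ on weight spaces.

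For generic $q$, the module $W_1(q^{m/2})\otimes W_m(q^{-1/2})$ has composition factors $W_{m+1}(1)$ and $W_{m-1}(q^{-1})$ \cite[Section 4.9]{CP}. The resulting trace identities are polynomial in $q^{\pm1/2}$, so they hold for all $q$. This proves the first relation.

For $m=\ell$ we have $\gamma_1=\gamma_\ell=0$, and the remaining $\gamma_i^2$ are those of $W_{\ell-2}$. The two extreme vectors contribute $e^{\pm2\pi i\ell P}=\zeta^{\pm\ell}$.
\end{proof}

\begin{proposition}\label{comm}
Between vectors of finite energy, and order by order in $\la,\tla$,
\begin{equation}\label{inf}
[L_0,\bT]=[\tilde L_0,\bT]=\tfrac\mu2[\Phi,\bT].
\end{equation}
Moreover, $\bT$ commutes with $U(t)$.
\end{proposition}

The proof is in Appendix A. In particular $\bT_0$ preserves levels, and so does $\bT_0^{(m)}$ by fusion. Let $T_0^{(m)}(z;p)$ be the eigenvalue on the vacuum of $F_p$, and put $T_0=T_0^{(1)}$.

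\section{The massless vacuum}

For $m=1$ only alternating words occur in \eqref{paths}. They correspond to step functions $\sigma:\mathbb R/2\pi\mathbb Z\to\{\pm1\}$ with jumps $2\ep_j$ at $u_j$. Writing $\hat\sigma_n=\int\sigma(u)e^{inu}du$, we have
\begin{equation}\label{gas}
T_0(z;p)=\sum_{n\in\mathbb N}z^n\int_{2n\text{ jumps}}e^{-ip\hat\sigma_0}\prod_{i<j}|e^{iu_i}-e^{iu_j}|^{2\ka\ep_i\ep_j}\,du .
\end{equation}
This function is entire and even in $p$.

We recall some known facts on the radial anharmonic oscillator. For $\Re p>0$, consider the following trace class operator on $L^2(\mathbb R,ds)$ and its determinant:
\[
B_p=\Gamma(1-\ka)^2e^{\ka s/2}(-\partial_s^2+e^s+p^2)^{-1}e^{\ka s/2},\qquad A(z;p)=\det(1-zB_p).
\]
Up to a scaling of $z$, this is the spectral determinant of the potential $x^{2/\ka-2}+(4k^2-\frac14)x^{-2}$. Put
\[
X(z)=\frac{2\sqrt\pi\,\Gamma(\xi/2)}{\Gamma((1+\xi)/2)}\big(\Gamma(1-\ka)^2z\big)^\rho .
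\]

\begin{lemma}\label{ode}
(See \cite{DT,BLZ4} and \cite[Section 5]{DDT}.)
\begin{enumerate}[(i)]
\item The function $A$ is entire of order $\rho$ in $z$ and continuous in $\ka$. It extends holomorphically to all $p$ such that $2p+m+n\ka\ne0$ for every nonzero $(m,n)\in\mathbb N^2$.
\item There is an entire function $\mathsf C(z;p)$, the Stokes multiplier, which is even in $p$ and satisfies
\begin{equation}\label{tq}
\mathsf C(z;p)A(z;p)=\zeta A(q^2z;p)+\zeta^{-1}A(q^{-2}z;p).
\end{equation}
\item For $k>-\frac12$ the zeros $z_j^0$ $(j\in\mathbb N)$ of $A$ are simple and positive, and $X(z^0_j)\sim2\pi j$.
\item $\displaystyle\tr B_p=\frac{\pi\,\Gamma(1-2\ka)\,\Gamma(\ka+2p)}{\sin(\pi\ka)\,\Gamma(1-\ka+2p)}$.
\end{enumerate}
\end{lemma}

For bounded $z$, the function $\mathsf C$ has order at most $1$ in $p$. This follows by solving the Volterra equation for the subdominant solutions in $|e^s|\ge1+|p|^2$, and applying Gronwall's inequality along the boundary.

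The next result is from \cite{BLZ4}. We follow its strategy, and use \eqref{paths} to verify the analytic properties in $p$ on which it rests.

\begin{proposition}\label{vac}
We have $T_0=\mathsf C$.
\end{proposition}

\begin{proof}
By continuity we may take $\ka$ irrational. For generic $p$, equation \eqref{tq} with $T_0$ in place of $\mathsf C$ has a unique formal solution $A_+=\sum a_nz^n$ with $a_0=1$. Let $A_-$ be the solution for $-p$. Their Casoratian is invariant under $z\mapsto q^2z$, so it is constant. Proposition \ref{fusion} then gives
\begin{equation}\label{wr}
(\zeta-\zeta^{-1})T_0^{(m-1)}(z)=\zeta^mA_+(q^mz)A_-(q^{-m}z)-\zeta^{-m}A_+(q^{-m}z)A_-(q^mz).
\end{equation}
The coefficient of $z^n$ is a combination of exponentials in $m$. Compare the terms $(\zeta q^n)^m$ in \eqref{wr} and \eqref{paths}. With brackets denoting the vacuum expectation, we get
\[
a_n=\frac{(1-\zeta^{-2})q^n}{(q-q^{-1})^{2n}}\sum_w\langle I(w)\rangle\sum_{i\in\mathbb N}\zeta^{-2i}\prod_{a=1}^n\big(1-q^{-2(i+h_a)}\big).
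\]
Here the geometric series are read as rational functions of $\zeta$.

Let $2p+n\ka=m$ be a positive integer. Then $a_n$ has at most a simple pole at $p$. The residue is proportional to $\sum_wq^{-2\sum h_a}\langle I(w)\rangle$, and hence to $\langle I(y^n\star x^n)\rangle=\langle I(y^n)I(x^n)\rangle$. By \eqref{wick}, the image of the vacuum under $I(x^n)$ is the integral of a symmetric periodic function. Rotation by $a$ multiplies its component of level $N$ by $e^{i(mn+N)a}$. So this vector is zero, and $a_n$ has no pole.

Let $t_n,\mathsf c_n$ be the coefficients of $z^n$ in $T_0,\mathsf C$. Cauchy's beta integral gives
\[
t_1=\frac{4\pi^2\,\Gamma(1-2\ka)}{\Gamma(1-\ka+2p)\Gamma(1-\ka-2p)},
\]
which equals $\mathsf c_1$ by Lemma \ref{ode}(ii),(iv). Let $n\ge2$ and assume that the lower coefficients agree. In \eqref{tq} the $n$th coefficient of the solution occurs with the factor $\zeta q^{2n}+\zeta^{-1}q^{-2n}-\zeta-\zeta^{-1}$. This factor vanishes at the points just considered, and both solutions are regular there. Thus $t_n-\mathsf c_n$ vanishes at these points and, being even, at their negatives. It follows that
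\[
f(p)=(t_n-\mathsf c_n)\,\Gamma(1-n\ka+2p)\,\Gamma(1-n\ka-2p)
\]
is even and entire, of order at most $1$.

We estimate $f$ on the rays $\arg p=\pm\pi/4$. There $\|B_p\|_1\le\sqrt2\tr B_{|p|}=O(|p|^{2\ka-1})$. By \eqref{tq},
\[
\mathsf c_n=O\big(|p|^{n(2\ka-1)}e^{2\pi|\Im p|}\big).
\]
In \eqref{gas}, $|e^{-ip\hat\sigma_0}|=e^{(2\pi-2L)|\Im p|}$, where $L$ is the total length of the $n$ arcs of one sign. H\"older's inequality and Lemma \ref{int} give the same bound for $t_n$, up to a factor $|p|^\delta$ with $\delta>0$ arbitrary. Hence $f=O(|p|^{1-n+\delta})$ on the four diagonal rays. By the Phragm\'en--Lindel\"of principle, $f=0$.
\end{proof}

For rational $\ka$ with denominator $\ell$, put $\mathbf S(z)=\bT^{(\ell-1)}(q^\ell z)$ and $S_0(z)=T_0^{(\ell-1)}(q^\ell z)$. By \eqref{wr} and continuity,
\[
S_0(z)=\frac{\sin2\pi\ell p}{\sin2\pi p}A(z;p)A(z;-p).
\]

\begin{lemma}\label{asy}
Let $|k|<\frac12$. The numbers $X(z_j^0)$ form a Bethe sequence with parameters $(0,k)$. As $z\to\infty$ in closed sectors avoiding the negative, respectively the positive, real axis,
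\[
T_0(z)=e^{X(z)\tan(\pi\xi/2)}(1+o(1)),\qquad S_0(z)=C_*e^{X(-z)/\sin\pi\rho}(1+o(1)).
\]
The constant $C_*$ is real. It is nonzero if $k=0$ or $k$ is irrational.
\end{lemma}

\begin{proof}
Form $Z$ from the numbers $X(z_j^0)$. By Hadamard's theorem, $e^{iZ}=\zeta^{-2}A(q^{-2}z)/A(q^2z)$. Since $|p|<\frac14$, formula \eqref{gas} shows that $T_0(z)>0$ for $z>0$. By \eqref{tq}, the positive solutions of $e^{iZ}=-1$ are then exactly the $z_j^0$. As $Z$ increases from $-4\pi p\in(-\pi,\pi)$, the Bethe equations follow.

Insert \eqref{roots} into the product for $A$ and sum by parts. Away from the positive axis,
\[
A(z;p)=C(-z)^{-k}\exp\Big(\frac{X(-z)}{2\sin\pi\rho}\Big)(1+o(1)),\qquad C>0 .
\]
This gives the formula for $S_0$. On a ray with $0<\arg z<\pi$ and $\arg z\ne2\pi\ka$, the first term on the right of \eqref{tq} exponentially dominates the second. This gives the formula for $T_0$ on such rays and on their conjugates. The Phragm\'en--Lindel\"of principle fills in the sectors between them.
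\end{proof}

\section{A growth estimate for the L-operators}

From now on $\ka$ is rational with denominator $\ell$, unless we say otherwise.

\begin{proposition}\label{growth}
Let $\mu$ range over a bounded subset of $\mathbb C$, and let $|z|\ge1$. For $|\arg z|\le\pi(1-\ka)$,
\[
\|\bT_1\one\|+|z|\,\|(\bT-T_0-\tla\bT_1)\one\|\le C\big|e^{X(z)\tan(\pi\xi/2)}\big| .
\]
For $|\arg(-z)|\le\pi(1-\ka)$,
\[
\|(\mathbf S-S_0)\one\|\le C|z|^{-1/2}\big|e^{X(-z)/\sin\pi\rho}\big| .
\]
The same holds with the two chiralities, and $z,\tilde z$, exchanged.
\end{proposition}

\begin{proof}
First put $\tla=0$. A step and its reverse have joint weight $z$ in $\bT$. In $\mathbf S$ they have joint weight $q^\ell z[i][\ell-i]=-z[i]^2$. After a diagonal conjugation, we may therefore assume in both cases that the $\gamma_i$ are positive and symmetric, with $\la^2=z$ or $\la^2=-z$ respectively. Write $X=X(\la^2)$. The sector in question is $\Re X\ge0$. Let $\tau$ be $\tan(\pi\xi/2)$ or $1/\sin\pi\rho$ respectively. We claim that
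\begin{equation}\label{prop}
\|\bL_Y\|\le C\exp\big(\tau|Y|\Re X/2\pi\big),
\end{equation}
with $C$ independent of $Y$.

On the upper boundary ray $q^{1/2}\la$ is imaginary, so $\cA$ is skew-adjoint and $\bL_Y$ is unitary. By the symmetry preceding \eqref{real}, each entry of $\bL_Y$ has norm at most $1$ on the lower ray as well. By \eqref{young}, $\bL_Y$ is of exponential type in $X$.

Now let $\la\ge1$ and fix an entry. Let $\Xi_Y$ be the sum, over its paths with their weights, of the integrals of $\prod|e^{iu_i}-e^{iu_j}|^{2\ka\ep_i\ep_j}$. The partial sums of the charges are bounded, because the paths have bounded height. Summation by parts then has two consequences.

First, $\sum\ep_je^{inu_j}$ is bounded for each $n$. So each matrix element between vectors of finite energy is $O(\Xi_Y)$.

Second, the logarithmic interaction between paths on two separated intervals is bounded. If $n|Y|<2\pi$, place $n$ separated copies of $Y$ on the circle. Join $n$ given paths into a closed path by adding steps in fixed subintervals of the gaps. All weights are positive, so $\Xi_Y^n$ is at most a constant times the vacuum trace at $p=0$. By Lemma \ref{asy}, $\Xi_Y=O(e^{\tau X/n})$.

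Apply the Phragm\'en--Lindel\"of principle in the half-plane to each matrix element. The resulting constant depends only on the boundary values, so each entry of $\bL_Y$ has norm at most $e^{\tau\Re X/n}$. An arbitrary interval $Y$ is a union of $\lfloor n|Y|/2\pi\rfloor+1$ such pieces. Multiply their estimates, apply the principle again, and let $n\to\infty$. This proves \eqref{prop}.

The coefficient of $\tla^b$ in the L-operator is an integral over $v_1>\dots>v_b$. Its integrand is a product of $b$ fields $\tilde V(v_j)$, constant matrices, and $b+1$ operators $\bL_Y$ at $\tla=0$. The intervals $Y$ partition $[0,2\pi]$. Apply this coefficient to $\one$ and take the squared norm. By \eqref{prop}, it is at most $C^{b+1}e^{2\tau\Re X}$ times the largest absolute integral of a neutral $2b$-point function of the $\tilde V$ over two simplices. By the proof of Lemma \ref{int}, that integral is at most $C^b\,b!/(b!)^2$. Sum over $b$, using $\tla=O(|z|^{-1/2})$. The proof for the other chirality is the same.
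\end{proof}

\section{The Bethe equations}

Let $k\in(0,\frac12)$ be irrational. Call $\mu_1>0$ \emph{admissible} if, for $0\le\mu\le\mu_1$, the lowest eigenvalue $\cE$ of $H$ is simple and has an eigenvector $\Omega$ with $\langle\Omega,\one\rangle=1$. By Lemma \ref{ham}, small $\mu_1$ are admissible. Moreover, any given $\mu_1$ is admissible when $k$ is small.

By Propositions \ref{fusion} and \ref{comm}, $\Omega$ is an eigenvector of each $\bT^{(m)}$, with eigenvalue $T^{(m)}=\langle\Omega,\bT^{(m)}\one\rangle$. We write $T,S$ for the eigenvalues of $\bT,\mathbf S$. By Proposition \ref{growth}, they have the asymptotics of Lemma \ref{asy} in the sectors of that proposition. This holds uniformly in $\mu$, both in the variable $z$ and in the variable $\tilde z$.

\begin{proposition}\label{bae}
Let $\mu_1$ be admissible and $0<\mu\le\mu_1$. There are positive numbers $z_j$ $(j\in\mathbb Z)$ such that
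\begin{equation}\label{TQ}
T(z)Q(z)=\zeta Q(q^2z)+\zeta^{-1}Q(q^{-2}z),\qquad Q(z)=\prod_{j\ge0}\Big(1-\frac z{z_j}\Big)\prod_{j<0}\Big(1-\frac{z_j}z\Big).
\end{equation}
The numbers $X(z_j)$ form a Bethe sequence with parameters $(2\pi M,k)$. The sum $\Sigma$ is real analytic in $\mu$.
\end{proposition}

\begin{proof}
\emph{Step 1: a divisor.} Consider the $\ell$-periodic recurrence
\[
\Psi_{j+1}+\Psi_{j-1}=T(q^{2j}z)\Psi_j .
\]
By Proposition \ref{fusion}, the solution with $\Psi_0=0$ and $\Psi_1=1$ is $\Psi_j=T^{(j-1)}(q^jz)$. The monodromy has determinant $1$, and its trace is
\[
(T^{(\ell)}-T^{(\ell-2)})(q^{\ell+1}z)=\zeta^\ell+\zeta^{-\ell}.
\]
Its eigenvalues $\zeta^{\pm\ell}$ are distinct. Locally in $z\in\mathbb C^*$ there are thus holomorphic Floquet solutions $\Psi^\pm$, with $\Psi_1^+\Psi_0^--\Psi_0^+\Psi_1^-=1$. They satisfy
\[
S(q^{2j}z)=(\zeta^\ell-\zeta^{-\ell})\Psi_j^+\Psi_j^- .
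\]
Let $\cD$ be the zero divisor of $\Psi_0^+$. It is well defined on $\mathbb C^*$ and varies continuously with $\mu$. By \eqref{real}, $\overline{\Psi^+_{-j}}$ is a Floquet solution at $\bar z$ with multiplier $\zeta^\ell$. So $\cD$ is invariant under conjugation. At a point of $\cD$ we have $\Psi^+_{-1}=-\Psi_1^+$, and therefore
\begin{equation}\label{zero}
S(z)=0,\qquad S(q^2z)-S(q^{-2}z)=2i\sin(2\pi\ell p)\,T(z).
\end{equation}

\emph{Step 2: no points come from infinity.} Let $z\in\cD$ be large. The first equation of \eqref{zero} forces $|\arg z|<\pi\ka$. The asymptotics then apply to all three terms of the second equation. With $X=X(z)$, they give
\[
C_*\big(e^{-iX}(1+o(1))-e^{iX}(1+o(1))\big)=2i\sin2\pi\ell p .
\]
Hence $\Im X$ is bounded and $\sin X$ tends to a nonzero constant. So for all large integers $n$, uniformly in $\mu$, the circle $|X|=\pi n$ contains no point of $\cD$. The number of points between two consecutive circles is therefore independent of $\mu$.

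At $\mu=0$ the divisor consists of the $z_j^0$, and by \eqref{roots} this number is $0$ or $1$. A single point is real by symmetry, and it is positive because $|\arg z|<\pi\ka$. The same argument applies as $\tilde z\to\infty$. In that variable, the divisor at $\mu=0$ consists of the zeros of $A(\tilde z;-p)$.

\emph{Step 3: the equations.} For small $\mu>0$, the remaining points of $\cD$ are close to zeros of $A(z;p)$ or of $A(\tilde z;-p)$. So all points are simple and positive. Label the first kind by $j\ge0$ and the second by $j<0$, in increasing order. Formula \eqref{mass} is equivalent to
\[
X(z)X(\tilde z)=(2\pi M)^2/4 .
\]
Thus Step 2 gives the asymptotics required in Definition \ref{bethe}.

As $\mu$ increases, the points stay positive up to and including the first collision, if there is one. In that range define $Q$ by \eqref{TQ}. The functions $\Lambda=\Psi_1^+/\Psi_0^+$ and $\zeta Q(q^2z)/Q(z)$ have the same divisor, and have order less than $1$ at $0$ and $\infty$. Their ratio is therefore $cz^n$. Since $\prod_{j=0}^{\ell-1}\Lambda(q^{2j}z)=\zeta^\ell$, we have $n=0$ and $c^\ell=1$. Continuity in $\mu$ gives $c=1$. This proves \eqref{TQ}.

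Evaluating \eqref{TQ} at $z_j$ gives $e^{iZ(X(z_j))}=-1$. Hence $Z(X(z_j))$ is constant in $\mu$. Letting $\mu\to0$ and using Lemma \ref{asy} for $\pm k$, we find that it equals $2\pi(j+\frac12)$. These values are distinct, so no collision occurs.

Finally, let $\mu$ vary in a small complex neighbourhood of a given value, and define $T$ by the Riesz projection. The estimates of Step 2 remain uniform. All the $z_j$ are then holomorphic in one neighbourhood, and the series $\Sigma$ converges uniformly there.
\end{proof}

\section{The energy}

We now relate $\cE$ to the Bethe roots. The first step is an expansion of $\bT_0$ as $z\to+\infty$. Let $\mE$ be expectation for the probability measure given by \eqref{gas} at $p=0$, and put $\chi=\mE\hat\sigma_0^2$.

\begin{lemma}\label{expand}
As $z\to+\infty$ we have $\chi\to0$. For fixed $p'\in\mathbb R$, on level $N$ of $F_{p'}$,
\[
\frac{\bT_0}{T_0(z;0)}=1-\frac{\ka\chi}2L_0+o(\chi),\qquad
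\Big\|\frac{\bT_0}{T_0(z;0)}-1\Big\|\le C(N+1)^2\chi .
\]
The constant $C$ is independent of $N$.
\end{lemma}

\begin{proof}
By Lemma \ref{asy}, $\mE\cos(p\hat\sigma_0)\to1$ for small $p$. As $|\hat\sigma_0|\le2\pi$, this gives $\chi\to0$.

The measure is a limit of ferromagnetic Ising measures. To see this, replace $\log|e^{iu}-1|$ in \eqref{gas} by $l_\delta(u)=\log(\delta+|e^{iu}-1|)$. Up to a constant and a change of $z$, the interaction becomes
\[
\exp\Big(-\frac\ka4\iint l_\delta''(u-v)\sigma(u)\sigma(v)\,du\,dv\Big),
\]
and $l_\delta''\le0$ on $(0,2\pi)$. The measure without interaction is the continuum limit of a nearest neighbour ferromagnet. Moreover, $l_\delta-l_0$ is nonnegative, decreasing on $(0,\pi)$ and increasing on $(\pi,2\pi)$. Since the charges alternate, the regularized weights are at most the original ones. So we may let $\delta\to0$ by dominated convergence.

Griffiths' first inequality says that all spin correlations are nonnegative. Newman's inequality \cite{Ne} bounds the even moments of $\hat\sigma_0$ by those of a Gaussian of variance $\chi$. Together they give
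\begin{equation}\label{mom}
\mE|\hat\sigma_n|^{2s}\le\mE\hat\sigma_0^{2s}\le(2s-1)!!\,\chi^s\qquad(s\in\mathbb N).
\end{equation}
By \eqref{wick},
\[
\frac{\bT_0}{T_0(z;0)}=\mE\big[e^{-ip'\hat\sigma_0}e^{\mathsf B}e^{-\mathsf B^*}\big],\qquad \mathsf B=-i\sqrt{\ka/2}\sum_{n>0}\hat\sigma_nb_{-n}.
\]
On levels at most $N$ we have $\|\mathsf B^*\|^2\le N\sum_{1\le n\le N}|\hat\sigma_n|^2$. By \eqref{mom}, the terms of degree $s$ in $\sigma$ contribute at most $(C(N+1)\sqrt\chi)^s$. Odd degrees contribute zero. This proves the norm estimate when $(N+1)^2\chi$ is small. Otherwise the estimate follows from \eqref{prop}.

By rotation invariance, the term of degree two is
\[
-\tfrac12p'^2\chi-\tfrac\ka2\sum_{n>0}\chi_nb_{-n}b_n,\qquad\chi_n=\mE|\hat\sigma_n|^2 .
\]
It remains to show that $\chi_n=\chi+o(\chi)$. Choose $p''$ with $2p''+\ka=-n$. The vacuum of $F_{p''}$ and level $n$ of $F_{p''+\ka}$ then have the same value of $L_0$. The part of \eqref{inf} of first order in $\tla$ shows that the level $n$ component of $\Gamma_+(0)1$ is an eigenvector of $\bT_0$ in $F_{p''+\ka}$, with eigenvalue $T_0(z;p'')$. Its coefficient of $b_{-n}1$ is nonzero. Comparing that coefficient to order $\chi$ gives
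\[
p''^2\chi=(p''+\ka)^2\chi+\ka n\chi_n+o(\chi),
\]
as required.
\end{proof}

We also need the following lemma, which is proved in Appendix A.

\begin{lemma}\label{analytic}
Fix $k\in(0,\frac12)$. The Taylor coefficients at the origin of $\cE$ in $\mu$, and of $T$ in $(\la,\tla)$, are real analytic functions of $\ka\in(0,\frac12)$.
\end{lemma}

\begin{proposition}\label{energy}
In the setting of Proposition \ref{bae}, we have $\cE=\cE_0-\Sigma/\pi$.
\end{proposition}

\begin{proof}
First assume $\ka<\frac14$. We compute $T/T_0-1$ as $z\to+\infty$ in two ways.

\emph{From the Hamiltonian.} The vectors $\bT_1\one$ and $\Phi\one$ lie in the sectors $P=p\pm\ka$, where $H_0>\cE_0$. The first-order part of \eqref{inf} gives
\[
\tla\bT_1\one=\mu(H_0-\cE_0)^{-1}(T_0-\bT_0)\Phi\one .
\]
On each component of $\Phi\one$ we have $L_0-p^2/\ka=\frac12(H_0-\cE_0)$. Pair with $\Omega$ and apply Lemma \ref{expand} level by level. The sum over levels is dominated, by that lemma and Lemma \ref{ham}(iii). With Proposition \ref{growth} we obtain
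\begin{equation}\label{way1}
\frac T{T_0}-1=\frac{\ka\chi}4(\cE_0-\cE)+o(\chi)+O(z^{-1}).
\end{equation}

\emph{From the roots.} By \eqref{roots}, $\log(z_j/z_j^0)=(D-D_0+o(1))/(4\pi^2\rho j^2)$. Hence, on rays other than the positive axis,
\[
\log\frac{Q(z)}{A(z;p)}=\text{const}+\sum_{j\ge0}\log\frac{z_j-z}{z_j^0-z}+O(z^{-1})
=\text{const}+c_1(D-D_0)(-z)^{-\rho}+o(|z|^{-\rho}).
\]
Here we passed to a Riemann integral, and $c_1$ is a positive multiple of $\int_0^\infty t^{1/\rho-2}(1+t^{1/\rho})^{-1}dt$. It does not depend on $\mu$.

On each ray $\arg z=\pm\pi/2$, one term of \eqref{TQ} exponentially dominates the other. It follows that $z^\rho(T/T_0-1)\to-2c_1(D-D_0)\cos\pi\rho$ on both rays. By the Phragm\'en--Lindel\"of principle, the same holds between them. Lemma \ref{sum} now gives
\begin{equation}\label{way2}
\frac T{T_0}-1=(c_2\Sigma+o(1))z^{-\rho},
\end{equation}
with $c_2>0$ independent of $\mu$.

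\emph{Comparison.} Put $\gamma(t)=\Gamma(t)/\Gamma(1-t)$ and $\mathsf g=\gamma(1-2\ka)\gamma(\ka+2p)\gamma(\ka-2p)>0$. As $\mu\to0$, second-order perturbation theory and Lemma \ref{ode}(iv) give
\begin{align*}
\frac{\cE_0-\cE}{\mu^2}&\to2\pi\int_{\mathbb C}|w|^{2\ka+4p-2}|1-w|^{-4\ka}d^2w=2\pi^2\mathsf g,\\
\frac{\Sigma}{\mu^2}&\to2\sin(2\pi\ka)\sin^2(\pi\ka)\,\partial_zA(0;p)\,\partial_zA(0;-p)=2\pi^3\mathsf g .
\end{align*}
Recall that $\chi$ does not depend on $\mu$. Comparing \eqref{way1} and \eqref{way2} at one small $\mu$ shows that $z^\rho\chi$ has a finite nonzero limit. Comparing them at any $\mu$ then shows that $(\cE_0-\cE)/\Sigma$ is constant. By the two limits above, the constant is $1/\pi$.

\emph{General $\ka$.} For any rational $\ka$, the function $\Lambda(z)=\zeta Q(q^2z)/Q(z)$ is holomorphic in $(\la,\tla)$ near the origin, since it is the ratio $\Psi_1^+/\Psi_0^+$. It satisfies
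\[
T(z)=\Lambda(z)+1/\Lambda(q^{-2}z).
\]
This equation determines its Taylor coefficients recursively from those of $T$. The denominators are $1-\zeta^{-2}q^{2n}$ with $n\in\mathbb Z$, and they do not vanish at rational $\ka$ because $k$ is irrational.

Let $d_n$ be the coefficient of $z^n$ in $\log(\Lambda/\zeta)$ at fixed $\mu$. Expanding the logarithms in $Q$ and $\phi$ gives, for small $\mu$,
\begin{equation}\label{series}
\Sigma=\sum_{n\ge1}n\cot(\pi n\ka)\,d_nd_{-n}.
\end{equation}
The terms with $\ell\mid n$ are to be read as zero, and for them $d_n=d_{-n}=0$. We have $|d_nd_{-n}|\le(C|\mu|)^{2n}$. So \eqref{series} is holomorphic at $\mu=0$, and each Taylor coefficient involves finitely many $n$.

By Lemma \ref{analytic}, each such coefficient is given by a single meromorphic function of $\ka$. This includes the terms with $\ell\mid n$, where a simple pole meets a zero of order at least two. For all rational $\ka<\frac14$, this function equals the corresponding coefficient of $\pi(\cE_0-\cE)$. The two are therefore identical. This proves the proposition for small $\mu$. Both sides are real analytic in $\mu$, so it holds up to $\mu_1$.
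\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling, we may take $R=2\pi$. Let $\ka\in(0,\frac12)$ be arbitrary. Choose rational $\ka_n\to\ka$, and irrational $k_n\downarrow0$ so small that $\mu$ is admissible for $(\ka_n,k_n)$. Proposition \ref{bae} provides Bethe sequences. By \eqref{eqZ}, they satisfy
\[
\Big|X_j-\frac{r^2}{4X_j}-2\pi j\Big|\le C,
\]
uniformly in $j$ and $n$. Hence a subsequence converges term by term, and the series $Z$ and $\Sigma$ converge with it. The limit is a Bethe sequence with parameters $(2\pi M,0)$. It is strictly increasing because the values $Z(X_j)$ are distinct. It is unique by Lemma \ref{nlie}. Proposition \ref{energy} and Lemma \ref{ham}(i) give $\cE_{2\pi}=-\frac1{12}-\Sigma/\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ddv}]
Put $r=MR$ and $X=re^\theta/2$. The integral equation is \eqref{eqZ}. By Theorem \ref{main} and Lemma \ref{sum},
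\[
\cE_R=-\frac\pi{6R}-\frac1{\pi R}\Big(\frac{r^2}{4g}+J-\frac{\pi^2}6\Big)=-\frac{M^2R}4\tan\frac{\pi\xi}2-\frac J{\pi R}.
\]
Uniqueness gives $X_jX_{-1-j}=r^2/4$, so $\mathsf Z$ is odd. Hence $J=r\Im\int_{\mathcal C}\sinh\theta\log(1+e^{i\mathsf Z})\,d\theta$. For large $r$, inequality \eqref{imZ} holds on the whole strip. We may then take $\mathcal C=\mathbb R+i\eta/2$, which gives $J=O(e^{-cr})$.
\end{proof}

\appendix
\section{Details of three proofs}

\begin{proof}[Proof of Lemma \ref{ham}]
Identify $\mathcal H$ with $L^2$ of the stationary law of the free field process $\beta\varphi=\varphi_0+\varphi'$. Here $\varphi_0$ is Brownian motion on $\mathbb R/2\pi\mathbb Z$ with variance $4\ka t$, and $\varphi'$ is the Ornstein--Uhlenbeck process of the oscillators. By definition,
\[
\langle f_1,U(t)f_2\rangle=e^{t/12}\,\mE\Big[\overline{f_1(\varphi(0))}\,f_2(\varphi(t))\,e^{ik\int_0^td\varphi_0}\,e^{\mu\mathsf A_t}\Big],\qquad
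\mathsf A_t=\int_0^t\!\!\int_0^{2\pi}2\,{:}\cos\beta\varphi{:}\,.
\]
For $|f|\le1$, Cauchy's identity gives
\[
\mE\Big|\iint f\,{:}e^{i\varphi'}{:}\Big|^{2n}\le C^n(n!)^{\max(1,4\ka)}.
\]
Since $4\ka<2$, the variable $e^{\mu\mathsf A_t}$ is entire in $\mu$ with values in every $L^s$, $s<\infty$, uniformly in the path $\varphi_0$. The free semigroup maps $L^2$ to $L^{2+\delta}$ for some $\delta>0$ \cite{Si}. By H\"older's inequality, any weight in the formula above defines an operator whose norm is at most a constant times its $L^s$ norm, for $s$ large. This proves boundedness and analyticity, and the Taylor series is the Dyson series.

Omitting the times $[0,\delta]$ from $\mathsf A_t$ gives the compact operator $e^{-\delta H_0}U(t-\delta)$. Letting $\delta\to0$ proves that $U(t)$ is compact. For continuity in $\ka$, condition on the endpoints and winding number of $\varphi_0$. The remaining fields are $\sqrt\ka$ times fixed Gaussian fields. The weight is then continuous in $\ka$ in probability, and so in every $L^s$. The Markov property and time reversal finish (i).

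For $k=0$ the weight is strictly positive, so (ii) follows from the Perron--Frobenius theorem.

For $\ka<\frac14$, Cauchy's identity shows that $\Phi$ itself lies in every $L^s$. Thus $\|e^{\mu\mathsf A_t}-1\|_4=O(t)$. For large $t$ the operator $U(t)$ maps $L^2$ to $L^4$, so $\Omega\in L^4$. Hence $\|(e^{-tH_0}-1)\Omega\|=O(t)$, and $\Omega$ is in the domain of $H_0$. Differentiating $\langle\Omega,U(t)\one\rangle$ at $t=0$ completes (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{comm}]
Write $\bT[\mathsf Y(u)]$ for the trace with $\mathsf Y(u)$ inserted at position $u$ in the ordered exponential. By \eqref{exch}, $\Phi_\ep(u)q^{\ep\h}$ commutes with $\cA(u')$ for $u'>u$. Likewise $\Phi_\ep(u)q^{-\ep\h}$ commutes with $\cA(u')$ for $u'<u$. Also $\Phi_\ep\Theta=\Theta\Phi_\ep q^{\ep\h}$. Therefore
\[
[\Phi,\bT]=2i\sin(\pi\ka)\,\mathbf Y,\qquad \mathbf Y=\sum_\ep\int_0^{2\pi}\bT\big[\Phi_\ep(u)[\ep\h]\big]\,du .
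\]

Next, the integrand of $\bT$ is unchanged when a factor $V_\ep e_\ep$ moves from position $0$ to position $2\pi$. Indeed, let $p'$ be the initial value of $P$. Let $d,\tilde d$ be the total charges of the other fields, so that $\tilde d=d+\ep$. The initial weight in $W$ changes by $2\ep$, which multiplies the two factors $\Theta$ by $e^{-4\pi i\ep p'}q^{-2\ep\tilde d}$. Moving $V_\ep$ contributes $q^{2\ep d}e^{4\pi i\ep p'}q^2$. The product is $1$. The computation for $\tilde V_\ep f_\ep$ is the same.

Now $i[L_0,\cdot\,]$ differentiates the integrand along the simultaneous rotation of all the fields $V$. The singular factors are invariant under this rotation. Along an orbit, the integrand is thus periodic and piecewise smooth. It jumps when a field $V_\ep$ passes a field $\tilde V_{\ep'}$, and the jump inserts $\la\tla V_\ep\tilde V_{\ep'}[e_\ep,f_{\ep'}]$. The integral of the derivative and the jumps sum to zero, so $[L_0,\bT]=i\la\tla\mathbf Y$. For the other chirality both signs are reversed, so $[\tilde L_0,\bT]=i\la\tla\mathbf Y$ as well. With \eqref{link} this proves \eqref{inf}. The argument is unchanged when further fields $\Phi_\ep$ are inserted at other times.

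Let $v,w$ have finite energy and let $0<\tau<t$. Expand $\langle v,U(t-\tau)\bT U(\tau)w\rangle$ in $\la,\tla$. Each coefficient is a finite sum of integrals covered by Lemma \ref{int}. Fix the positions of the fields in the two Dyson series, and vary $\tau$. Between their times, differentiation in $\tau$ replaces $\bT$ by $[H_0,\bT]$. When $\tau$ passes the time of a field $\mu\Phi_\ep(u)$, there is a jump that inserts $-\mu[\Phi_\ep(u),\bT]$. The one-sided limits exist by uniform integrability. After integrating over the positions, the two contributions cancel by \eqref{inf}. So the matrix element is independent of $\tau$. Letting $\tau\to0$ and $\tau\to t$ gives $U(t)\bT=\bT U(t)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{analytic}]
For real $\ka$ and small complex $\mu$, the spectral gap gives
\[
T=\lim_{t\to\infty}\frac{\langle\one,\bT U(t)\one\rangle}{\langle\one,U(t)\one\rangle},\qquad
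e^{-\cE}=\lim_{t\to\infty}\frac{\langle\one,U(1)U(t)\one\rangle}{\langle\one,U(t)\one\rangle}.
\]
The convergence is locally uniform, so it holds for each Taylor coefficient. Such a coefficient is the integral of a truncated correlation function, in which the fields of $\bT$, or of $U(1)$, count as one block. The correlation function of a configuration that is not neutral is zero. By Lemma \ref{int}, these integrals are holomorphic for $0<\Re\ka<\frac12$.

Suppose that the largest gap between consecutive times has length $L\ge1$. If the fields beyond the gap have total charge $d\neq0$, Wick's formula supplies the factor $e^{-2\ka(d^2+2kd)L}$. This decays because $|k|<\frac12$. If $d=0$, the interaction across the gap is $1+O(e^{-L})$. So every correlation function factors across the gap, with an error $O(e^{-cL})$ times its local singular factors. The factored terms cancel in the truncated function.

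Divide time into unit intervals. By Lemma \ref{int}, the singular factors have uniformly bounded integrals over products of these intervals. The number of such products with largest gap at most $L$ is polynomial in $L$. The integrals therefore converge as $t\to\infty$, locally uniformly in $0<\Re\ka<\frac12$, and their limits are holomorphic.
\end{proof}

\end{document}
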